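\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\be}{\mathbf e}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
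\DeclareMathOperator{\Hess}{Hess}

\title[Non-uniqueness for the Schr\"odinger flow]{Sharp non-uniqueness for the two-dimensional Schr\"odinger flow with small energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study uniqueness for the Schr\"odinger flow from the round two-sphere into a compact K\"ahler manifold. We construct a smooth K\"ahler metric on a complex torus for which there are data of arbitrarily small energy with a continuum of energy-conserving solutions. These solutions are strong limits of smooth solutions, and they are continuous in time with values in $H^s\cap W^{1,p}$ for all $s<5/4$ and $p<\infty$. Hence the small-energy well-posedness theory on $\R^2$ does not extend to compact surfaces, even above the scaling regularity. Our solutions satisfy $\exp(|\nabla u|^r)\in L^\infty_tL^1_x$ for every $r<2$. We also prove that uniqueness always holds when $r=2$, so that this exponent is the exact threshold.
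\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Riemannian manifold and let $(\cN,J,h)$ be a compact K\"ahler manifold. The Schr\"odinger flow for a map $u:[0,T]\times M\to\cN$ is the initial value problem
\begin{equation}\label{eq:SF}
\pa_tu=J(u)\tau(u),\qquad u(0)=u_0,
\end{equation}
where $\tau(u)$ is the tension field. It is the Hamiltonian flow of the energy
\[E(u):=\frac12\int_M|\nabla u|^2\,dx,\]
and for $\cN=\Sp^2$ it is the Landau--Lifshitz equation $\pa_tu=u\times\Delta u$. When $M$ is a surface, the energy space $H^1$ is critical for the scaling, while $H^s$ with $s>1$ and $W^{1,p}$ with $p>2$ are subcritical.

For maps from Euclidean space to $\Sp^2$, local smooth solutions and global weak solutions were obtained in \cite{SSB86}. The local theory for K\"ahler targets is due to Ding and Wang \cite{DW01}, and another approach was given by McGahagan \cite{M07}. Uniqueness at low regularity is more delicate. As Ding pointed out in \cite{D02}, it was at first unknown even for some of the solutions of \cite{DW01}. McGahagan \cite{M07} and Song and Wang \cite{SW18} proved it for solutions with bounded gradient and suitably integrable second derivatives. For maps from $\R^2$ to $\Sp^2$, Shimizu \cite{S20} reached the $H^2$ level by using Yudovich's argument \cite{Y63}. Weak--strong results can be found in \cite{JS12,MZW08}.

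On $\R^2$, dispersion takes the theory down to the energy space. Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT11} proved global well-posedness for small energy when $\cN=\Sp^2$. Answering a question of Tataru, Li \cite{L23} did the same for \emph{every} compact K\"ahler target. In particular, the solution map on smooth data of small energy extends continuously to $H^1(\R^2)$. On compact surfaces much less is known. For a general target, the best result we know of is that of Tu and Zhou \cite{TZ26}, who proved local well-posedness in $H^s(\mathbb T^2)$ for $s>11/6$. As far as we are aware, it has remained open whether \eqref{eq:SF} on a compact surface is well-posed for small data in the energy space, or at least in all the subcritical spaces, and whether such solutions are unique.

Our first purpose is to show that the answer is negative on the round sphere. To fix the notion of solution, we embed $\cN$ isometrically in a Euclidean space, and we regard $J(y)$, $y\in\cN$, as the skew-symmetric matrix that first projects onto $T_y\cN$ and then applies the complex structure. Thus $J(u)\tau(u)=J(u)\Delta u$.

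\begin{definition}\label{def:weak}
Let $M$ be closed. A map $u\in L^\infty(0,T;H^1(M;\cN))\cap C([0,T];L^2)$ is called a weak solution to \eqref{eq:SF} if $u(0)=u_0$ and
\[\pa_tu=\dv(J(u)\nabla u)-\nabla(J(u))\cdot\nabla u\]
holds in the sense of distributions on $(0,T)\times M$.
\end{definition}

\begin{theorem}\label{thm:non}
Let $M=\Sp^2$ be the round sphere. There exists a smooth K\"ahler metric on $\cN=\C^7/(\mathbb Z+i\mathbb Z)^7$, which can be taken arbitrarily close to the flat metric in $C^\infty$, with the following property. For every $\e>0$, there exist $T>0$, a map $u_0:\Sp^2\to\cN$ with $E(u_0)<\e$, and pairwise distinct weak solutions $u^\sigma$, $\sigma\in[0,1]$, to \eqref{eq:SF} on $[0,T]$ with the same initial data $u_0$. Moreover, for all $s<5/4$, $p<\infty$ and $0<r<2$,
\begin{enumerate}
\item $u^\sigma\in C([0,T];H^s\cap W^{1,p})$, and $u^\sigma$ is the limit in this space of smooth solutions;
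\item $E(u^\sigma(t))=E(u_0)$ for all $t\in[0,T]$;
\item $\displaystyle\sup_{0\le t\le T}\int_{\Sp^2}\exp\big(|\nabla u^\sigma(t)|^r\big)\,dx<\infty$.
\end{enumerate}
\end{theorem}

By (1), the solution map on smooth data has no continuous extension at $u_0$ in any of these spaces. Thus uniqueness cannot be restored by admitting only limits of smooth solutions. Our second result shows that the range of $r$ in (3) is optimal.

\begin{theorem}\label{thm:uni}
Let $M$ be a closed Riemannian manifold of any dimension and let $\cN$ be any compact K\"ahler manifold. Then, for given $u_0$, there is at most one weak solution to \eqref{eq:SF} such that $\exp(c|\nabla u|^2)\in L^\infty(0,T;L^1(M))$ for some $c>0$.
\end{theorem}

\begin{remark}
The solutions of Theorem \ref{thm:non} are also solutions on $\Sp^2\times M'$ for any closed $M'$. Hence the exponent $2$ in Theorem \ref{thm:uni} is sharp in every dimension at least two. The target metric is constructed for the purpose, and we make no claim about $\cN=\Sp^2$. We also do not claim that the Sobolev exponent $5/4$ is optimal.
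\end{remark}

Let us describe the construction. We write $L:=i\pa_t+\Delta$ and call a solution of $L\phi=0$ a \emph{free wave}. The target contains a flat, totally geodesic complex submanifold, and $u^0$ is a free wave inside it. This wave is the sum of a smooth part $a$ and infinitely many highest weight spherical harmonics $b_n$, which concentrate on different meridians. A small normal perturbation $\xi$ of $u^0$ obeys
\begin{equation}\label{eq:lin}
L\xi+W\bar\xi=0,\qquad \xi:(0,T]\times\Sp^2\to\C^3,
\end{equation}
where the symmetric matrix $W$ is the curvature of the target evaluated on $\nabla u^0$. Since $a$ embeds space-time in the target, we can prescribe when and where each $b_n$ meets curvature. During the time interval $[\frac1{n+1},\frac1n]$, a perturbation of the harmonic $b_{n+1}$ emits a low-frequency wave, this wave seeds a perturbation of $b_n$, and the seed is amplified by parametric resonance. In this way a perturbation comes down from infinite frequency, starting from zero at $t=0$.

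Several ideas in the proof come from earlier work. Highest weight harmonics were used by Burq, G\'erard and Tzvetkov \cite{BGT02} to show that the flow of the cubic Schr\"odinger equation on $\Sp^2$ is not uniformly continuous in certain spaces $H^s$ with $s<1/4$, and our exponent $5/4$ reflects the same concentration. Passing a solution through infinitely many modes is the classical scheme for linear non-uniqueness \cite{CJS87,P63}. For the Navier--Stokes equations, non-uniqueness from lacunary data was obtained by Coiculescu and Palasek \cite{CP25}. Fitting the nonlinearity to an embedded solution is an idea of Tao \cite{T18}, and the use of high-order approximate solutions to compensate for a crude energy estimate follows Grenier \cite{G00}. Theorem \ref{thm:uni} combines the distance functional of \cite{SW18} with Yudovich's argument.

In Section \ref{sec:2}, we derive \eqref{eq:lin} and show that a large class of potentials $W$ comes from K\"ahler metrics. Section \ref{sec:3} constructs $W$ together with an approximate solution to \eqref{eq:lin} that vanishes at $t=0$. In Section \ref{sec:4}, we correct it to exact solutions of \eqref{eq:SF} and prove Theorem \ref{thm:non}. Section \ref{sec:5} contains the proof of Theorem \ref{thm:uni}.

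\section{Derivation of \eqref{eq:lin}}\label{sec:2}

Throughout the paper, a dot between complex tangent vectors of $\Sp^2$ denotes the complex \emph{bilinear} extension of the metric, and Greek subscripts denote holomorphic or antiholomorphic derivatives. In a holomorphic chart with K\"ahler potential $K$, the equation \eqref{eq:SF} reads
\begin{equation}\label{eq:chart}
Lw+F(w,\nabla w)=0,\qquad F^\mu:=\Gamma^\mu_{\alpha\gamma}(w)\nabla w^\alpha\cdot\nabla w^\gamma,\qquad \Gamma^\mu_{\alpha\gamma}=K^{\mu\bar\beta}K_{\alpha\gamma\bar\beta}.
\end{equation}

\subsection{Linearization along a flat submanifold}
We write $w=(z,\zeta)\in\C^4\times\C^3$ and $z=(z',z_4)\in\C^3\times\C$.

\begin{lemma}\label{lem:F}
Let $S(z)$ be a smooth function with values in the complex symmetric $3\times3$ matrices, and let
\[K=|z|^2+|\zeta|^2+\Re\big(\bar\zeta^\top S(z)\bar\zeta\big).\]
Then, as a smooth function of $(w,\nabla w)$ near $\{\zeta=0\}$,
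\[F(w,\nabla w)=\Big(0,\ \big(S_{\alpha\gamma}(z)\nabla z^\alpha\cdot\nabla z^\gamma\big)\bar\zeta\Big)+O(|\zeta|^2+|\nabla\zeta|^2).\]
\end{lemma}

\begin{proof}
We have $\pa K/\pa\bar\zeta=\zeta+S(z)\bar\zeta$. The holomorphic Hessian of this function, evaluated on $\nabla w$, is exactly $(S_{\alpha\gamma}\nabla z^\alpha\cdot\nabla z^\gamma)\bar\zeta$. The function $\pa K/\pa\bar z-z$ is quadratic in $(\zeta,\bar\zeta)$, so its holomorphic Hessian evaluated on $\nabla w$ is $O(|\zeta|^2+|\nabla\zeta|^2)$. Since $K_{\alpha\bar\beta}=\delta_{\alpha\beta}+O(|\zeta|)$, the claim follows.
\end{proof}

\subsection{Prescribing the potential}
For $\e>0$, we define the free wave
\[a(t,x):=\e e^{-2it}x\in\C^3,\qquad x\in\Sp^2\subset\R^3.\]
It is an embedding of $[-\frac12,\frac12]\times\Sp^2$. By the tubular neighborhood theorem, the formula
\begin{equation}\label{eq:coord}
z'=\e e^{-2it}\big((1+\varsigma)x+i\nu\big),\qquad |t|<\tfrac12,\quad x\in\Sp^2,\quad \varsigma\in\R,\quad \nu\in T_x\Sp^2,
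\end{equation}
with $|\varsigma|+|\nu|$ small, defines smooth coordinates $(t,x,\varsigma,\nu)$ on an open subset of $\{|z'|<2\e\}$.

\begin{lemma}\label{lem:S}
Let $\Sigma\subset[-\frac14,\frac14]\times\Sp^2$ be compact. Let $P_0,P_2$ be smooth functions and let $P_1$ be a smooth time-dependent vector field on $\Sp^2$, all with symmetric matrix values and supported in $\Sigma$. Then there exists a symmetric matrix function
\[S(z)=\Phi_0(z')+z_4\Phi_1(z')+\tfrac12z_4^2\Phi_2(z')\]
such that, for every smooth function $g(t,x)$, the map $z=(a,g)$ satisfies
\begin{equation}\label{eq:S}
S_{\alpha\gamma}(z)\nabla z^\alpha\cdot\nabla z^\gamma=P_2\nabla g\cdot\nabla g+P_1\cdot\nabla g+P_0,\qquad |t|<\tfrac12.
\end{equation}
The functions $\Phi_j$ are smooth and compactly supported in the domain of the coordinates \eqref{eq:coord}, and $(t,x)\in\Sigma$ on their supports. For fixed $\e$, they tend to zero in $C^\infty$ when $P_0,P_1,P_2$ do.
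\end{lemma}

\begin{proof}
We argue entry by entry. For a function $\Phi$ on $\C^3$, we set
\[\cD\Phi:=\Phi_\alpha(a)\nabla a^\alpha,\qquad \cD^2\Phi:=\Phi_{\alpha\gamma}(a)\nabla a^\alpha\cdot\nabla a^\gamma.\]
We claim that $(\Phi\circ a,\cD\Phi,\cD^2\Phi)$ can be any given triple $(G_0,G_1,G_2)$ supported in $\Sigma$. For $y\in T_x\Sp^2$ and $X=da(y)$, we have $d\nu(X)=0$ and $d\nu(iX)=y$. Hence the holomorphic derivative of $\nu$ along $X$ is $-\frac i2y$. Since $\nu\circ a=0$, it follows that, for a tangent vector field $A_1(t,x)$ and a function $A_2(t,x)$,
\[\cD(A_1\cdot\nu)=-\tfrac i2A_1,\qquad \cD(A_2|\nu|^2)=0,\qquad \cD^2(A_2|\nu|^2)=-A_2.\]
We regard $G_0$ as a function of $z'$ through \eqref{eq:coord} and take
\[\Phi=G_0+A_1\cdot\nu+A_2|\nu|^2,\qquad A_1=2i(G_1-\cD G_0),\qquad A_2=\cD^2(G_0+A_1\cdot\nu)-G_2,\]
multiplied by a fixed cutoff in $(\varsigma,\nu)$. This proves the claim, with the stated support and continuity properties.

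The left-hand side of \eqref{eq:S} is equal to
\[\cD^2\Phi_0+g\cD^2\Phi_1+\tfrac12g^2\cD^2\Phi_2+2\nabla g\cdot(\cD\Phi_1+g\cD\Phi_2)+\Phi_2(a)\nabla g\cdot\nabla g.\]
It therefore suffices to choose $\Phi_0$, $\Phi_1$, $\Phi_2$ for the triples $(0,0,P_0)$, $(0,\frac12P_1,0)$, $(P_2,0,0)$, respectively.
\end{proof}

\section{Approximate solution to \eqref{eq:lin}}\label{sec:3}

We fix a number $A\ge2$, whose value will be chosen in Section \ref{sec:4}. All indices in this section satisfy $n\ge n_0$, where $n_0$ is sufficiently large depending on $A$. We set
\[N_n:=2^{2^n},\quad \lambda_n:=N_n(N_n+1),\quad \delta_n:=n^{-3},\quad \alpha_n:=\big(e^{\sqrt n}\log N_n\big)^{1/2},\quad I_n:=\big[\tfrac1{n+1},\tfrac1n\big].\]
Note that $N_{n+1}=N_n^2$. We write $N_n^{o(1)}$ for a quantity that is at most $C_\epsilon N_n^\epsilon$ for every $\epsilon>0$, with $C_\epsilon$ independent of $n$ and $n_0$.

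Let $\chi\in C_c^\infty((-2,2);[0,1])$ be equal to $1$ on $[-1,1]$. We divide $I_n$ into four consecutive intervals $I_{n,1},\dots,I_{n,4}$ of equal length, with midpoints $t_{n,k}$. The function $\theta_{n,k}(t):=\chi((t-t_{n,k})/\delta_n)$ is supported in the middle half of $I_{n,k}$. For $t\in I_n$, we define
\[\gamma(t):=A\log N_n\,\frac{\theta_{n,3}(t)}{\int\theta_{n,3}\,dt},\qquad Z(t):=N_n^{-2A}\exp\int_{1/(n+1)}^t\gamma(t')\,dt'.\]
Then $Z$ is smooth on $(0,1/n_0]$, and
\begin{equation}\label{eq:Z}
Z'=\gamma Z,\qquad Z(1/n)=N_n^{-A},\qquad N_n^{-2A}\le Z\le N_n^{-A}\quad\mbox{on }I_n.
\end{equation}
This section is devoted to the following statement.

\begin{proposition}\label{prop:app}
Let $W$ be the potential defined in \eqref{eq:W} below. There exists a smooth function $\xi:(0,1/n_0]\times\Sp^2\to\C^3$ such that $\|\xi(1/n)\|_{L^2}\ge\frac12Z(1/n)$ and, for $t\in I_n$,
\begin{equation}\label{est:xi}
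\|\xi\|_{H^5}\le N_{n+1}^{10}Z,\qquad \|L\xi+W\bar\xi\|_{H^4}\le N_{n+1}^{10}Z^2.
\end{equation}
Moreover, with $|W|$ denoting the operator norm, we have for $t\in I_n$
\begin{equation}\label{est:W}
|W(t,x)|\le\tfrac{10}7\gamma(t)+1,\qquad \|W(t)\|_{C^4}\le N_{n+1}^5.
\end{equation}
\end{proposition}

\begin{remark}
The function $\xi$ grows like $Z$, whereas the energy method allows errors to grow like $Z^{10/7}$. Since $10/7<2$, errors of size $Z^2$ will remain negligible.
\end{remark}

\subsection{Preliminaries}
For $x\in\Sp^2$, we define
\[q_n(x):=x_3+i\big(x_1\cos\tfrac1n+x_2\sin\tfrac1n\big),\qquad \ell_n(x):=-x_1\sin\tfrac1n+x_2\cos\tfrac1n,\]
so that $|q_n|^2=1-\ell_n^2$. Let $\Theta_n$ be the rotation field that preserves $\ell_n$ and satisfies $\Theta_nq_n=iq_n$. Let $\cH_n$ be the space of spherical harmonics of degree $N_n$, and let $\Pi_n$ be the orthogonal projection onto it. We write $\la f,g\ra:=\int_{\Sp^2}f\bar g\,dx$, and $\|\cdot\|$ denotes the $L^2$-norm. We define
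\[\beta_n:=\frac{q_n^{N_n}}{\|q_n^{N_n}\|}\in\cH_n,\qquad b_n(t,x):=\frac{\alpha_n}{N_n}e^{-i\lambda_nt}q_n(x)^{N_n},\qquad b:=\sum_{n\ge n_0}b_n.\]
Each $b_n$ is a free wave. As $N\to\infty$, we have
\begin{equation}\label{eq:gauss}
\int_{\Sp^2}|q_n|^{2N}dx=2\pi\int_{-1}^1(1-y^2)^Ndy\sim2\pi\sqrt{\pi/N}.
\end{equation}
In particular, $\|\beta_n\|_{L^\infty}\le CN_n^{1/4}$.

With $\rho:=(x_1^2+x_2^2)^{1/2}$, we introduce a cutoff near the $n$-th meridian that vanishes near the poles, and a neighborhood of its support:
\[\psi_n:=\chi(\ell_n/\delta_n)\big(1-\chi(\rho/\rho_0)\big),\qquad \Omega_n:=\{|\ell_n|<4\delta_n,\ \rho>\rho_0/2\}.\]
The probability measure $|\beta_n|^2dx$ is invariant under the flow of $\Theta_n$, and its mass outside $\{|\ell_n|\le\delta_n\}$ tends to zero. We can therefore fix a small absolute constant $\rho_0>0$ such that, for large $n$,
\begin{equation}\label{eq:psi}
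\int_{\Sp^2}(1-\psi_n)|\beta_n|^2dx\le10^{-3}.
\end{equation}

\begin{lemma}\label{lem:b}
The functions $b_n$ have the following properties.
\begin{enumerate}
\item $\nabla b_n\cdot\nabla b_n=-\alpha_n^2e^{-2i\lambda_nt}q_n^{2N_n}$ and $\Theta_nb_n=i\alpha_ne^{-i\lambda_nt}q_n^{N_n}$.
\item For $s<5/4$, $p<\infty$ and $0<r<2$,
\[\sum_n\sup_t\|b_n(t)\|_{H^s\cap W^{1,p}}<\infty,\qquad \sup_t\int_{\Sp^2}\exp(|\nabla b(t)|^r)\,dx<\infty.\]
\item If $j\ne n$, then $\|b_j\|_{C^k(\R\times\Omega_n)}\le C_k\exp(-N_j^{3/4})$ for every $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent(1) We have $q_n=c\cdot x$ for a vector $c\in\C^3$ with $c\cdot c=0$. Hence $\nabla q_n=c-q_nx$ and $\nabla q_n\cdot\nabla q_n=-q_n^2$. This gives the first identity, and the second follows from $\Theta_nq_n=iq_n$.

\smallskip\noindent(2) By \eqref{eq:gauss}, $\|b_n\|_{H^s}\le C\alpha_nN_n^{s-5/4}$ and $\|b_n\|_{W^{1,p}}\le C\alpha_nN_n^{-1/(2p)}$, and these bounds are summable. Next, the set $\Xi_n:=\{|\ell_n|\le N_n^{-1/3}\}$ has measure $4\pi N_n^{-1/3}$. We have $|\nabla b_n|\le2\alpha_n$ everywhere, and $|\nabla b_n|\le2^{-n}$ outside $\Xi_n$. Almost every $x$ belongs to only finitely many $\Xi_n$. If $n$ is the largest such index, then $|\nabla b|\le1+2\sum_{j\le n}\alpha_j\le C\alpha_n$ at $x$. Therefore,
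\[\int_{\Sp^2}\exp(|\nabla b|^r)\,dx\le C+C\sum_nN_n^{-1/3}\exp(C\alpha_n^r).\]
The sum is finite, because $\alpha_n^r=o(\log N_n)$ for $r<2$.

\smallskip\noindent(3) In terms of the longitude $\varphi$, we have $\ell_j=\rho\sin(\varphi-\frac1j)$. Hence, on $\Omega_n$,
\[|\ell_j|\ge\tfrac{\rho_0}2\big|\sin(\tfrac1n-\tfrac1j)\big|-4n^{-3}\ge cj^{-2},\]
where we used $|\frac1n-\frac1j|\ge\frac12\max\{n^{-2},j^{-2}\}$. Thus the derivatives of $b_j$ of order at most $k$ are bounded on $\R\times\Omega_n$ by $C_kN_j^{2k}\exp(-c'N_jj^{-4})$.
\end{proof}

The amplification is governed by the real-linear operator
\[\cT_n:\cH_n\to\cH_n,\qquad \cT_nX:=\Pi_n\big(\psi_nq_n^{2N_n}\bar X\big),\]
which is symmetric for the real inner product $\Re\la\cdot,\cdot\ra$. Let $\kappa_n$ be its largest eigenvalue, and let $Y_n$ be a corresponding unit eigenvector.

\begin{lemma}\label{lem:T}
We have $\kappa_n\ge\frac7{10}$, and all the other eigenvalues of $\cT_n$, counted with multiplicity, are at most $\frac12$. Furthermore, $|\la\psi_n\beta_n,Y_n\ra|\ge\frac12$.
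\end{lemma}

\begin{proof}
We omit the index $n$. By \eqref{eq:gauss}, the number $\kappa^0:=\int|q|^{2N}|\beta|^2dx\le1$ tends to $2^{-1/2}$. Hence, by \eqref{eq:psi},
\[\kappa\ge\Re\la\cT\beta,\beta\ra\ge\kappa^0-10^{-3}\ge\tfrac7{10}.\]
The eigenvalues of $-i\Theta$ on $\cH$ are $-N,\dots,N$, they are simple, and $\beta$ belongs to the eigenvalue $N$. Expanding $X\in\cH$ in the eigenbasis, we find $\int q^{2N}\bar X^2dx=\kappa^0\la\beta,X\ra^2$. Since $|2\psi-1|\le1$ and $|q|\le1$, this yields
\begin{equation}\label{eq:form}
2\Re\la\cT X,X\ra\le\kappa^0\Re\big(\la\beta,X\ra^2\big)+\|X\|^2.
\end{equation}
On the real hyperplane $\Re\la\beta,X\ra=0$, the right-hand side is at most $\|X\|^2$. The min--max principle then gives the bound on the other eigenvalues. Finally, \eqref{eq:form} with $X=Y$ gives $|\la\beta,Y\ra|^2\ge\frac25$. Therefore $|\la\psi\beta,Y\ra|\ge\sqrt{2/5}-10^{-3/2}\ge\frac12$.
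\end{proof}

\subsection{Interaction with a single harmonic}
For a smooth function $f$ on $I\times\Sp^2$ and a positive function $m(t)$, we write $f=\cO_n(m)$ if, for each fixed $j$ and $k$,
\[\big\|\pa_t^j(1-N_n^{-2}\Delta)^kf(t)\big\|\le N_n^{o(1)}m(t),\qquad t\in I.\]
Suppose that $m$ is constant. For an element of $\cH_n$, this is just a bound in $L^2$. For a free wave, it says that each Sobolev norm is at most $N_n^{o(1)}m$, since $\pa_tf=i\Delta f$. In particular, $\cO_n(m)$ and $\cO_{n+1}(m)$ have the same meaning for free waves.

Let $I=[t_-,t_+]$ be an interval of length at most one. Let $c:I\to\C$ and $g:I\to[0,\infty)$ be smooth and supported in the interior of $I$, and suppose that each of their $C^k$-norms is $N_n^{o(1)}$. We consider the system
\begin{equation}\label{eq:block}
\begin{aligned}
&R_1:=L\phi+U\bar\eta=0,\qquad R_2:=(L+\lambda_n)\eta+U\bar\phi+V\bar\eta=0,\\
&U:=N_n^{-1}c(t)\psi_n\beta_n,\qquad V:=-i\kappa_n^{-1}g(t)\psi_nq_n^{2N_n},
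\end{aligned}
\end{equation}
and we set $m(t):=\exp\int_{t_-}^tg\,dt'$.

\begin{lemma}\label{lem:block}
Let $\phi_-=\cO_n(1)$ be a free wave, and let $X_-\in\cH_n$ with $X_-=\cO_n(1)$. Then there exists a smooth pair $(\phi,\eta)=\cO_n(m)$, depending real-linearly on $(\phi_-,X_-)$, whose errors in \eqref{eq:block} satisfy
\[R_1,R_2=\cO_n(N_n^{-2A}m).\]
It is equal to $(\phi_-,X_-)$ near $t_-$, and to $(\phi_+,X_+)$ near $t_+$, where $\phi_+$ is a free wave and $X_+\in\cH_n$. Moreover, the following hold.
\begin{enumerate}
\item If $g=0$, then
\begin{align*}
\phi_+(t)&=\phi_-(t)+i\int_Ie^{i(t-t')\Delta}\big(U(t')\bar X_-\big)\,dt'+\cO_n(N_n^{-3/2}),\\
X_+&=X_-+i\int_I\Pi_n(U\bar\phi_-)\,dt+\cO_n(N_n^{-3/2}).
\end{align*}
\item If $c=0$, then $\phi=\phi_-$ and
\[X_+=\exp\big(\kappa_n^{-1}\log m(t_+)\,\cT_n\big)X_-+\cO_n\big(N_n^{-3/4}m(t_+)\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
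We omit the index $n$. Let $I'$ be a compact interval in the interior of $I$ that contains the supports of $c$ and $g$. Each spatial derivative of $\psi q^N$ or $\psi q^{2N}$ costs at most a factor $CN$. Hence multiplication by $V$ preserves the class $\cO(m)$, and multiplication by $U$ maps it into $\cO(N^{-3/4}m)$. The distance from $\lambda$ to the rest of the spectrum of $-\Delta$ is $2N$. Therefore,
\[\mathcal G:=(\Delta+\lambda)^{-1}(1-\Pi)\]
maps $\cO(m)$ into $\cO(N^{-1}m)$. Finally, since $\kappa$ is the largest eigenvalue of $\cT$, the propagator from $t'$ to $t\ge t'$ of the equation $\dot X=\kappa^{-1}g\cT X$ on $\cH$ has norm $m(t)/m(t')$.

\smallskip\noindent$\bullet$ (First approximation): Let $X$ solve $\dot X=\kappa^{-1}g\cT X$ with $X(t_-)=X_-$. This equation is equivalent to $i\dot X+\Pi(V\bar X)=0$. We take
\[\phi=\phi_-,\qquad \eta=X+\eta^\perp,\qquad \eta^\perp:=-\mathcal G(V\bar X).\]
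The errors are $R_1=U\bar\eta$ and $R_2=i\pa_t\eta^\perp+V\overline{\eta^\perp}+U\bar\phi_-$. They are $\cO(N^{-3/4}m)$ and vanish for $t\notin I'$.

\smallskip\noindent$\bullet$ (Correction): Suppose that the errors $R_1,R_2$ are $\cO(\epsilon m)$ and vanish for $t\notin I'$. We solve
\[L\tilde\phi=-R_1,\qquad \pa_t\tilde X=\kappa^{-1}g\cT\tilde X+i\Pi R_2,\qquad \tilde\phi(t_-)=\tilde X(t_-)=0,\]
and we set
\[\tilde\eta:=\tilde X+\tilde\eta^\perp,\qquad \tilde\eta^\perp:=-\mathcal G\big(R_2+V\overline{\tilde X}\big).\]
The operators $\pa_t$ and $\Delta$ commute with $L$, and $m$ is nondecreasing, so Duhamel's formula gives $\tilde\phi=\cO(\epsilon m)$. The bound on the propagator gives $\|\tilde X\|\le N^{o(1)}\epsilon m$, and the time derivatives of $\tilde X$ are estimated by differentiating its equation. Thus $\tilde X=\cO(\epsilon m)$ and $\tilde\eta^\perp=\cO(N^{-1}\epsilon m)$. After adding $(\tilde\phi,\tilde\eta)$ to $(\phi,\eta)$, the errors become
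\[U\overline{\tilde\eta}\qquad\mbox{and}\qquad i\pa_t\tilde\eta^\perp+V\overline{\tilde\eta^\perp}+U\overline{\tilde\phi}.\]
They are $\cO(N^{-3/4}\epsilon m)$. They vanish for $t\notin I'$, because $U$ and $\tilde\eta^\perp$ do.

\smallskip
We repeat the correction $\lceil3A\rceil$ times. Each step is real-linear. After the interval $I'$, each correction consists of a free wave and a constant element of $\cH$. If $g=0$, the first errors are $U\bar X_-$ and $U\bar\phi_-$, the first correction gives the two integrals in (1), and the later ones are $\cO(N^{-3/2})$. If $c=0$, then $R_1$ vanishes at every step and all corrections are $\cO(N^{-3/4}m)$, which gives (2).
\end{proof}

\subsection{Transfer between two harmonics}
For $X\in\cH_{n+1}$, we define the free wave
\[\cE_nX(t):=i\int\theta_{n,1}(t')e^{i(t-t')\Delta}\big(\psi_{n+1}\beta_{n+1}\bar X\big)\,dt'.\]
The effect of the wave emitted by $Y_{n+1}$ on the mode $Y_n$ is measured by
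\[f_n(t):=\int_{\Sp^2}(\cE_nY_{n+1})(t)\,\psi_n\bar\beta_nY_n\,dx,\qquad d_n:=\int\theta_{n,2}|f_n|^2dt.\]

\begin{lemma}\label{lem:transfer}
For every $k$, we have $\|\cE_nX(t)\|_{H^k}\le n^{C_k}\|X\|$ and $\|f_n\|_{C^k(\R)}\le n^{C_k}$. Moreover, $e^{-Cn^4}\le d_n\le n^C$. In particular, both $d_n$ and $d_n^{-1}$ are $N_n^{o(1)}$.
\end{lemma}

\begin{proof}
Let $\pi_l$ be the projection onto the harmonics of degree $l$. Its kernel is bounded by $(2l+1)/(4\pi)$, and
\[\cE_nX(t)=i\sum_{l\ge0}\hat\theta_l\,e^{-il(l+1)t}\pi_l\big(\psi_{n+1}\beta_{n+1}\bar X\big),\qquad \hat\theta_l:=\int\theta_{n,1}(t')e^{il(l+1)t'}dt'.\]
We have $|\hat\theta_l|\le C_k(1+\delta_nl^2)^{-k}$ for all $k$, and $\|\psi_{n+1}\beta_{n+1}\bar X\|_{L^1}\le\|X\|$. This proves all the upper bounds. It also shows that
\[f_n(t)=\sum_{l\ge0}c_le^{-il(l+1)t},\qquad \sum_{l\ge0}|c_l|\le D:=n^C.\]
By Lemma \ref{lem:T}, the constant term satisfies
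\[|c_0|=\frac{\hat\theta_0}{4\pi}\,|\la\psi_{n+1}\beta_{n+1},Y_{n+1}\ra|\,|\la\psi_n\beta_n,Y_n\ra|\ge\frac{\delta_n}{30}.\]
The function $f_n$ extends holomorphically to the half-plane $\Im t<0$, where $|f_n|\le D$ and $|f_n(t-iy)-c_0|\le De^{-2y}$. Hence $|f_n(t_{n,2}-iy)|\ge\delta_n/60$ for $y=C'\log n$ with $C'$ large. Seen from this point, the interval $I':=[t_{n,2}-\delta_n,t_{n,2}+\delta_n]$ has harmonic measure at least $\delta_n/(2y)$. Since $\log(|f_n|/D)$ is subharmonic and nonpositive, we obtain
\[\log\frac{\delta_n}{60D}\le\frac{\delta_n}{2y}\log\frac{\max_{I'}|f_n|}D.\]
Thus $\max_{I'}|f_n|\ge\exp(-Cn^3\log^2n)$. Together with $|f_n'|\le n^C$ and $\theta_{n,2}=1$ on $I'$, this gives the lower bound on $d_n$.
\end{proof}

We can now define the potential. Let $\be_0,\be_1,\be_2$ be the standard basis of $\C^3$, let $[n]\in\{1,2\}$ have the same parity as $n$, and set
\[\mathsf A_n:=\be_0\be_{[n]}^\top+\be_{[n]}\be_0^\top,\qquad \mathsf B_n:=\be_{[n]}\be_{[n]}^\top.\]
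We define $W:=\sum_{n\ge n_0}(W_{n,1}+W_{n,2}+W_{n,3})$, where $W_{n,k}$ vanishes for $t\notin I_{n,k}$ and is given on $I_{n,k}$ by
\begin{equation}\label{eq:W}
\begin{aligned}
W_{n,1}&:=N_{n+1}^{-1}\,\theta_{n,1}\,\psi_{n+1}\beta_{n+1}\,e^{-i\lambda_{n+1}t}\,\mathsf A_{n+1},\\
W_{n,2}&:=-iN_n^{-1}\,\theta_{n,2}f_n\,\psi_n\beta_n\,e^{-i\lambda_nt}\,\mathsf A_n,\\
W_{n,3}&:=-i\kappa_n^{-1}\,\gamma\,\psi_nq_n^{2N_n}\,e^{-2i\lambda_nt}\,\mathsf B_n.
\end{aligned}
\end{equation}

\subsection{Proof of Proposition \ref{prop:app}}
The bounds \eqref{est:W} follow from $\kappa_n\ge\frac7{10}$, $\|\beta_n\|_{L^\infty}\le CN_n^{1/4}$ and Lemma \ref{lem:transfer}. On $I_n$, we look for $\xi$ in the form
\begin{equation}\label{eq:ansatz}
\xi=\phi\,\be_0+e^{-i\lambda_{n+1}t}\eta_{n+1}\,\be_{[n+1]}+e^{-i\lambda_nt}\eta_n\,\be_{[n]}.
\end{equation}
On $I_{n,1}$, the equation \eqref{eq:lin} is the system \eqref{eq:block} with index $n+1$ for $(\phi,\eta_{n+1})$. On $I_{n,2}$ and $I_{n,3}$, it is the system \eqref{eq:block} with index $n$ for $(\phi,\eta_n)$. In each case, the remaining component of $\xi$ only has to be a free wave.

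Let $\mathcal B_n:=\{X\in\cH_n:\|X-Y_n\|\le N_n^{-1/4}\}$. We follow an element $X\in\mathcal B_{n+1}$ through the three intervals. All the estimates below are uniform in $X$.

\smallskip\noindent$\bullet$ (Emission on $I_{n,1}$): We apply Lemma \ref{lem:block} (1) with index $n+1$, $c=\theta_{n,1}$ and data $(0,X)$. Let $\phi^*$ be $N_{n+1}$ times the outgoing wave. By Lemma \ref{lem:transfer} and $N_{n+1}^{-1/4}=N_n^{-1/2}$,
\[\phi^*=\cE_nX+\cO_{n+1}(N_{n+1}^{-1/2})=\cE_nY_{n+1}+\cO_n(N_n^{-1/2}).\]
In particular, $\phi^*=\cO_n(1)$.

\smallskip\noindent$\bullet$ (Seeding on $I_{n,2}$): We apply Lemma \ref{lem:block} (1) with index $n$, $c=-i\theta_{n,2}f_n$ and data $(\phi^*,0)$. Let $X^*$ be $N_nd_n^{-1}$ times the outgoing element of $\cH_n$. Then
\[X^*=d_n^{-1}\int\theta_{n,2}f_n\,\Pi_n\big(\psi_n\beta_n\overline{\phi^*}\big)\,dt+\cO_n(N_n^{-1/2}).\]
The estimates on $\phi^*$ also hold in $L^\infty$, since they concern free waves. Hence, by the definitions of $f_n$ and $d_n$,
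\[\|X^*\|\le N_n^{o(1)},\qquad |\la X^*,Y_n\ra-1|\le N_n^{-1/2+o(1)}.\]

\smallskip\noindent$\bullet$ (Amplification on $I_{n,3}$): We apply Lemma \ref{lem:block} (2) with $g=\gamma$ and data $(0,X^*)$, so that $m(t_+)=N_n^A$. Let $\mathcal M_nX$ be $N_n^{-A}$ times the outgoing element of $\cH_n$. By Lemma \ref{lem:T}, the operator $\exp(\kappa_n^{-1}A\log N_n\,\cT_n)$ multiplies $Y_n$ by $N_n^A$, and it has norm at most $N_n^{5A/7}$ on the real orthogonal complement of $Y_n$. Since $A\ge2$, we get
\[\|\mathcal M_nX-Y_n\|\le N_n^{o(1)}\big(N_n^{-1/2}+N_n^{-2A/7}+N_n^{-3/4}\big)\le N_n^{-1/4}.\]

\smallskip\noindent$\bullet$ (Gluing): The map $\mathcal M_n$ is real-linear, and it sends the compact set $\mathcal B_{n+1}$ into $\mathcal B_n$. Starting from $Y_j$ at level $j$ and letting $j\to\infty$ along a diagonal subsequence, we find $X_n\in\mathcal B_n$ such that $X_n=\mathcal M_nX_{n+1}$ for all $n\ge n_0$. We define positive amplitudes by
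\[\mu_{n_0}:=N_{n_0}^{-A},\qquad \mu_n=d_nN_n^{A-3}\mu_{n+1}.\]
Since $1\le N_n^3d_n^{-1}\le N_n^4$ and $\prod_{j<n}N_j\le N_n$, we have
\begin{equation}\label{eq:mu}
Z(1/n)\le\mu_n\le N_n^4Z(1/n).
\end{equation}

We perform the three steps with $X=X_{n+1}$ and multiply the resulting pairs by
\[\mu_{n+1},\qquad N_n^{-2}\mu_{n+1},\qquad d_nN_n^{-3}\mu_{n+1},\]
respectively. We use them in \eqref{eq:ansatz} for $(\phi,\eta_{n+1})$ on $I_{n,1}$, for $(\phi,\eta_n)$ on $I_{n,2}$, and for $\eta_n$ on $I_{n,3}$. We set $\eta_n=0$ on $I_{n,1}$, and otherwise continue each component of $\xi$ as a free wave. By the choice of the factors, the pieces match smoothly. Finally, on $I_{n,4}$, we multiply $\phi$ and $\eta_{n+1}$ by a smooth function of $t$ that equals $1$ near the left endpoint and $0$ near the right endpoint, and whose derivative is $O(n^2)$. Then
\[\xi=\mu_ne^{-i\lambda_nt}X_n\be_{[n]}\quad\mbox{near }t=1/n,\]
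from both sides. Thus $\xi$ is smooth, and the lower bound on $\|\xi(1/n)\|$ follows from \eqref{eq:mu}.

It remains to verify \eqref{est:xi}. By Lemma \ref{lem:block} and \eqref{eq:mu}, we have on $I_n$
\[\|\xi\|_{H^5}\le N_{n+1}^{5+o(1)}\mu_{n+1}\exp\int_{1/(n+1)}^t\gamma\,dt'\le N_{n+1}^{9+o(1)}Z.\]
On the first three intervals, the error is bounded in $H^4$ by $N_{n+1}^{8+o(1)}N_n^{-2A}Z$, and $N_n^{-2A}\le Z$. On $I_{n,4}$, the error comes only from the cutoff, and it is bounded in $H^4$ by $N_{n+1}^{4+o(1)}\mu_{n+1}\le N_{n+1}^{8+o(1)}N_n^{-2A}$. On this interval, $N_n^{-2A}=Z^2$. This completes the proof. \qed

\section{Proof of Theorem \ref{thm:non}}\label{sec:4}

We first fix a small $\e>0$ and carry out the construction in the ball $\{|w|<3\e\}$ of $\C^7$, viewed as a chart of the torus. The integer $n_0$ will be large depending on $\e$.

\subsection{Construction of the metric}
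By Lemma \ref{lem:b} (1), each $W_{n,k}$ has the form $G\,\Theta_jb_j$ or $G\,\nabla b_j\cdot\nabla b_j$, where $j\in\{n,n+1\}$ and $G$ is a smooth symmetric matrix function supported in $\supp\theta_{n,k}\times\supp\psi_j$. For $k=1,2$, each space-time $C^l$-norm of $G$ is at most $N_n^{-3/4+o(1)}$. For $k=3$, we have $G=i\kappa_n^{-1}\alpha_n^{-2}\gamma\psi_n\mathsf B_n$, and the choice of $\alpha_n$ gives
\[\|G\|_{C^l}\le C_lA\,n^{3l+3}e^{-\sqrt n}.\]
All these bounds are summable in $n$.

We now substitute $b_j=b-(b-b_j)$. By Lemma \ref{lem:b} (3), all the derivatives of $b-b_j$ are bounded on $\R\times\Omega_j$, uniformly in $j$ and $n_0$. Hence
\begin{equation}\label{eq:WP}
W=P_2\nabla b\cdot\nabla b+P_1\cdot\nabla b+P_0,
\end{equation}
where $P_0,P_1,P_2$ are smooth on $\R\times\Sp^2$ and tend to zero in $C^\infty$ as $n_0\to\infty$. They are supported in the closure $\Sigma$ of the union of the supports of the functions $G$. Let $S$ be given by Lemma \ref{lem:S}, and define
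\[K:=|w|^2+\chi\big(|(z_4,\zeta)|/\e\big)\Re\big(\bar\zeta^\top S(z)\bar\zeta\big).\]
The function $K-|w|^2$ is smooth and compactly supported in $\{|w|<3\e\}$, and it tends to zero in $C^\infty$ as $n_0\to\infty$. For large $n_0$, we may therefore assume that its $C^{10}$-norm is at most one, and that $K$ defines a K\"ahler metric $h$ with
\begin{equation}\label{eq:h}
1.004^{-1}|X|\le|X|_h\le1.004|X|.
\end{equation}
We may also assume that $\sum_{n\ge n_0}\sup_t\|b_n\|_{L^\infty\cap H^1}\le\e/2$. All the maps below then take their values in the region where the cutoff in $K$ is equal to one.

\subsection{Uniform estimate for smooth solutions}
We use the following theorem of Ding and Wang \cite{DW01}; see also \cite{D02}. For a closed surface $M$, a compact K\"ahler target and smooth initial data, \eqref{eq:SF} has a unique local smooth solution, whose existence time is bounded from below in terms of the $H^3$-norm of the data.

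We fix $\sigma\in[0,1]$. For an integer $m>n_0$, we define the smooth free wave
\[z^m:=\Big(a,\sum_{n=n_0}^mb_n\Big).\]
Let $w^m$ be the smooth solution to \eqref{eq:chart} that is equal to $(z^m,\sigma\xi)$ at time $t=1/m$, and write
\[w^m=(z^m,\sigma\xi)+v^m.\]

\begin{proposition}\label{prop:uniform}
There is an absolute constant $A$ with the following property. If $n_0$ is sufficiently large, then for every $m>n_0$ and $\sigma\in[0,1]$, the solution $w^m$ exists on $[1/m,1/n_0]$ and satisfies
\[\|v^m(t)\|_{H^4}\le Z(t)^{7/5},\qquad \|\pa_tv^m(t)\|\le C.\]
\end{proposition}

\begin{proof}
We write $w=w^m$, $v=v^m$ and $\omega:=w-(z^m,0)=(0,\sigma\xi)+v$. By the local theory and a continuity argument, it suffices to prove the bounds on any interval starting at $1/m$ on which $\|v\|_{H^4}\le Z$. Let $t\in I_n$ with $n<m$, and set $\Lambda:=N_{n+1}$. We assume that $A\ge100$. By \eqref{eq:Z} and \eqref{est:xi},
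\begin{equation}\label{eq:omega}
Z\le\Lambda^{-A/2},\qquad \|\omega\|_{H^4}\le2\Lambda^{10}Z,\qquad \|\omega\|_{C^2}\le Z^{1/2}.
\end{equation}
Below, $C$ and $C_0$ denote absolute constants. In particular, they do not depend on $A$.

\smallskip\noindent$\bullet$ (Equation for $v$): For $X\in\C^7$ with last three components $X^\zeta$, we set $\cW X:=(0,W\overline{X^\zeta})$. Let $W^m$ be the right-hand side of \eqref{eq:WP} with $b$ replaced by $\sum_{j=n_0}^mb_j$, and define $\cW^m$ accordingly. By Lemmas \ref{lem:F} and \ref{lem:S},
\[F(w,\nabla w)=\cW^m\omega+Q(t,x,\omega,\nabla\omega),\]
where $Q$ is smooth and vanishes to second order at $(\omega,\nabla\omega)=0$. Since $Lz^m=0$, we obtain
\begin{equation}\label{eq:v}
Lv+\cW v+Q=R,\qquad R:=-\sigma(0,L\xi+W\bar\xi)-(\cW^m-\cW)\omega.
\end{equation}
Lemma \ref{lem:b} (3) gives $\|W^m-W\|_{C^4}\le e^{-N_m}\le Z$. Hence $\|R\|_{H^4}\le C\Lambda^{10}Z^2$.

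\smallskip\noindent$\bullet$ (Estimate of $Q$): The harmonics $b_j$ with $j>n+1$ are not controlled in $H^4$ by powers of $\Lambda$, but they are concentrated where the metric is flat. Indeed, if $w(t,x)$ lies in the support of $K-|w|^2$, then Lemma \ref{lem:S} and \eqref{eq:omega} show that $(t,x)$ is within distance $C\e^{-1}Z^{1/2}$ of $\Sigma$. This distance is less than $\delta_{n+1}$, so $x$ lies in a compact subset of $\Omega_n\cup\Omega_{n+1}$. Elsewhere, $\Gamma(w)$ and $Q$ vanish. On $\Omega_n\cup\Omega_{n+1}$, Lemma \ref{lem:b} (3) gives
\[\|z^m\|_{C^5}+\|\pa_tz^m\|_{L^\infty}\le\Lambda^5.\]

Let $B:=\Gamma(w)(\nabla w,\cdot)$ and $B_t:=\Gamma(w)(\pa_tw,\cdot)$ be the matrices of the pull-back connection. The derivative of $Q$ with respect to $\nabla\omega$ is $2B$. Therefore, the only term of $\Delta^2Q$ with five derivatives of $\omega$ is $2B\cdot\nabla\Delta^2\omega$. By the chain rule and \eqref{eq:omega}, the sum of the other terms is bounded pointwise by
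\[\Lambda^C\Big(\|\omega\|_{C^2}\sum_{j\le4}|\nabla^j\omega|+|\nabla^3\omega|^2\Big),\]
and its $L^2$-norm is at most $\Lambda^C\|\omega\|_{H^4}^2$ by the Sobolev embedding. By Lemma \ref{lem:F}, $\Gamma(z,0)(X,\cdot)=0$ whenever $X^\zeta=0$. Consequently,
\[|B|+|\dv B|+|B_t|\le\Lambda^C\big(\|\omega\|_{C^2}+\|\pa_t\omega\|_{L^\infty}\big),\]
and the equation $L\omega=-F$ gives $\|\pa_t\omega\|_{L^\infty}\le\Lambda^C\|\omega\|_{C^2}$. We also use the $H^5$-bound on $\xi$ to replace $\nabla\Delta^2\omega$ by $\nabla\Delta^2v$. In this way we find an absolute constant $C_0\ge10$ such that, for $j=0,2$,
\begin{equation}\label{eq:Q}
\|\Delta^jQ-2B\cdot\nabla\Delta^jv\|\le\Lambda^{C_0}Z^2,\qquad |B|+|iB_t+\dv B+B\cdot B|\le\Lambda^{C_0}Z.
\end{equation}
We now fix $A:=200C_0$, so that $\Lambda^{C_0}\le Z^{-1/100}$.

\smallskip\noindent$\bullet$ (Energy estimate): Let $D_t:=\pa_t+B_t$, $D:=\nabla+B$ and $\|X\|_h^2:=\int|X|_{h(w)}^2dx$. This connection preserves the Hermitian metric. Hence, for a smooth $\C^7$-valued function $X$, integration by parts yields
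\[\frac12\frac d{dt}\|X\|_h^2\le\|X\|_h\,\|iD_tX+D^kD_kX\|_h,\]
where
\[iD_tX+D^kD_kX=LX+2B\cdot\nabla X+(iB_t+\dv B+B\cdot B)X.\]
We take $X=\Delta^jv$ with $j=0,2$. By \eqref{eq:v} and \eqref{eq:Q},
\begin{equation}\label{eq:energy}
\frac12\frac d{dt}\|\Delta^jv\|_h^2\le\|\Delta^jv\|_h\big(\|\Delta^j(\cW v)\|_h+CZ^{2-1/100}\big).
\end{equation}
We introduce the weighted norm
\[y(t):=\big(\|v\|_h^2+Z^{8/100}\|\Delta^2v\|_h^2\big)^{1/2}.\]
By elliptic regularity and interpolation, $\|v\|_{H^k}\le CZ^{-k/100}y$ for $0\le k\le4$. Thus, \eqref{est:W} implies
\[Z^{4/100}\|\Delta^2(\cW v)-\cW\Delta^2v\|\le CZ^{4/100}\Lambda^5\|v\|_{H^3}\le Cy.\]
Moreover, $\|\cW X\|_h\le1.01(\frac{10}7\gamma+1)\|X\|_h$ by \eqref{est:W} and \eqref{eq:h}. We combine these bounds with \eqref{eq:energy} and $Z'=\gamma Z$. Since $1.01\cdot\frac{10}7+\frac4{100}<\frac32$, we arrive at
\[\frac12\frac d{dt}y^2\le\Big(\frac32\gamma+C\Big)y^2+CZ^{2-1/100}y.\]
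This inequality does not involve $n$. Therefore, $\tilde y:=Z^{-3/2}y$ satisfies $\frac d{dt}\tilde y^2\le C(\tilde y^2+\tilde y)$ and $\tilde y(1/m)=0$. Gr\"onwall's lemma gives $\tilde y\le C$, and hence
\[\|v\|_{H^4}\le CZ^{3/2-4/100}\le Z^{7/5}\]
for large $n_0$. This improves the assumption $\|v\|_{H^4}\le Z$. The bound on $\pa_tv$ follows from \eqref{eq:v}.
\end{proof}

\subsection{Passage to the limit}
We extend $v^m$ by zero to $[0,1/m]$, and we set $\xi(0):=0$. By \eqref{est:xi}, $\xi\in C([0,1/n_0];H^5)$. By Proposition \ref{prop:uniform} and the Arzel\`a--Ascoli theorem, a subsequence of $v^m$ converges in $C([0,1/n_0];H^3)$ to a function $v^\sigma$ with
\[v^\sigma(0)=0,\qquad \|v^\sigma(t)\|_{H^4}\le Z(t)^{7/5}.\]
We define
\[u^\sigma:=(a,b,\sigma\xi)+v^\sigma,\qquad u_0:=(a(0),b(0),0),\qquad T:=\frac1{2n_0}.\]
Then $u^\sigma(0)=u_0$ and $E(u_0)\le C\e^2$.

By Lemma \ref{lem:b} (2), the smooth solutions $w^m(\cdot+1/m)$ converge along the subsequence to $u^\sigma$ in $C([0,T];H^s\cap W^{1,p})$, for all $s<5/4$ and $p<\infty$. In particular, they converge uniformly and in $C([0,T];H^1)$. Hence $u^\sigma$ is a weak solution in the sense of Definition \ref{def:weak}, and it conserves the energy. Since $|\nabla u^\sigma|_h\le C(1+|\nabla b|)$, property (3) follows from Lemma \ref{lem:b} (2), used with a slightly larger exponent $r$. Finally, if $\sigma\ne\sigma'$, then Proposition \ref{prop:app} gives
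\[\|u^\sigma(1/n)-u^{\sigma'}(1/n)\|\ge\tfrac12|\sigma-\sigma'|Z(1/n)-2Z(1/n)^{7/5},\]
which is positive for large $n$. Thus the solutions are pairwise distinct.

It remains to obtain one metric that works for all $\e$. We choose pairwise disjoint balls of radii $3\e_k\to0$ in the flat torus $\C^7/(\mathbb Z+i\mathbb Z)^7$. In the $k$-th ball, we perform the construction above with $\e=\e_k$, and with $n_0$ so large that $\|K-|w|^2\|_{C^{k+2}}\le2^{-k}$. The sum of these perturbations is smooth, and it defines a K\"ahler metric on the torus. By increasing the integers $n_0$, we can make this metric as close to the flat one in $C^\infty$ as we wish. The solutions constructed in the $k$-th ball stay in that ball, and their energy is at most $C\e_k^2$. This proves Theorem \ref{thm:non}. \qed

\section{Proof of Theorem \ref{thm:uni}}\label{sec:5}

Let $d$ be the distance function of $\cN$. We equip $\cN\times\cN$ with the product K\"ahler structure, and we again denote its complex structure by $J$. The function $d^2$ is smooth near the diagonal. Its Hessian was estimated in \cite[Section 2.3]{SW18}. The following lemma records that the leading term cancels on the pair $(\Xi,J\Xi)$, so that no derivative of the difference of two solutions has to be controlled.

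\begin{lemma}\label{lem:hess}
In a neighborhood of the diagonal of $\cN\times\cN$, every tangent vector $\Xi$ satisfies
\[|\Hess d^2(\Xi,J\Xi)|\le Cd^2|\Xi|^2.\]
\end{lemma}

\begin{proof}
Let $\Xi=(X_0,X_1)$ be a vector at $(y_0,y_1)$. Let $c:[0,1]\to\cN$ be the minimal geodesic from $y_0$ to $y_1$, so that $|\dot c|=d$. We identify the tangent spaces along $c$ by parallel transport, which commutes with $J$. Let $X$ be the Jacobi field with boundary values $X_0$ and $X_1$. The Jacobi equation gives $|\ddot X|\le Cd^2|X|$. For small $d$, it follows that $|X|\le C|\Xi|$ and $\dot X=X_1-X_0+O(d^2|\Xi|)$. By the second variation formula,
\[\frac12\Hess d^2(\Xi,\Xi)=\int_0^1\Big(|\dot X|^2-\la\mathrm{Rm}(X,\dot c)\dot c,X\ra\Big)\,ds=|X_1-X_0|^2+O(d^2|\Xi|^2).\]
By polarization,
\[\frac12\Hess d^2(\Xi,J\Xi)=\la X_1-X_0,J(X_1-X_0)\ra+O(d^2|\Xi|^2),\]
where $\la\cdot,\cdot\ra$ now denotes the Riemannian metric. The first term on the right-hand side vanishes.
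\end{proof}

Let $u$ and $\tilde u$ be two weak solutions as in Theorem \ref{thm:uni} with the same initial data. Then $w:=(u,\tilde u)$ is a weak solution with values in $\cN\times\cN$. Expanding the exponential, we get
\begin{equation}\label{eq:Lp}
\big\||\nabla w(t)|^2\big\|_{L^p}\le Cp,\qquad 1\le p<\infty,
\end{equation}
for almost every $t$. Since $w\in C([0,T];L^2)$, interpolation shows that $w$ is continuous on $[0,T]\times M$. It therefore suffices to prove that if $u=\tilde u$ at some time, which we may take to be $0$, then $u=\tilde u$ for a short time afterwards. On a short interval, $w$ stays in the neighborhood of Lemma \ref{lem:hess}.

Let $G$ be a smooth, compactly supported function on the ambient space that agrees with $d^2$ near the diagonal of $\cN\times\cN$, and define
\[y(t):=\int_Md(u,\tilde u)^2dx=\int_MG(w)\,dx.\]
By Definition \ref{def:weak} and \eqref{eq:Lp}, $\pa_tw\in L^\infty(0,T;H^{-1})$. Hence $y$ is absolutely continuous, and we may test the equation with $G'(w)\in L^\infty(0,T;H^1)$. We have $J^\top G'=-J\operatorname{grad}d^2$, and $J$ is parallel. Thus, in a local orthonormal frame of $M$,
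\[y'=\int_M\sum_k\pa_k\big(J\operatorname{grad}d^2(w)\big)\cdot\pa_kw\,dx=-\int_M\sum_k\Hess d^2(\pa_kw,J\pa_kw)\,dx.\]
Since $d$ is bounded, Lemma \ref{lem:hess}, H\"older's inequality and \eqref{eq:Lp} yield
\[y'\le C\int_Md(u,\tilde u)^2|\nabla w|^2dx\le Cp\,y^{1-1/p},\]
with $C$ independent of $p$. Integrating the resulting inequality for $(y+\epsilon)^{1/p}$ and letting $\epsilon\to0$, we obtain $y(t)\le(Ct)^p$. Letting $p\to\infty$, we conclude that $y(t)=0$ for all small $t$. This proves Theorem \ref{thm:uni}. \qed

\begin{thebibliography}{99}

\bibitem{BIKT11} I. Bejenaru, A. D. Ionescu, C. E. Kenig and D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. 173 (2011), 1443--1506.

\bibitem{BGT02} N. Burq, P. G\'erard and N. Tzvetkov, \emph{An instability property of the nonlinear Schr\"odinger equation on $S^d$}, Math. Res. Lett. 9 (2002), 323--335.

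\bibitem{CP25} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, arXiv:2503.14699.

\bibitem{CJS87} F. Colombini, E. Jannelli and S. Spagnolo, \emph{Non-uniqueness in hyperbolic Cauchy problems}, Ann. of Math. 126 (1987), 495--524.

\bibitem{D02} W. Ding, \emph{On the Schr\"odinger flows}, Proceedings of the International Congress of Mathematicians (Beijing, 2002), Vol. II; arXiv:math/0304263.

\bibitem{DW01} W. Ding and Y. Wang, \emph{Local Schr\"odinger flow into K\"ahler manifolds}, Sci. China Ser. A 44 (2001), 1446--1464.

\bibitem{G00} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem{JS12} R. L. Jerrard and D. Smets, \emph{On Schr\"odinger maps from $T^1$ to $S^2$}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 637--680.

\bibitem{L23} Z. Li, \emph{Global Schr\"odinger map flows to K\"ahler manifolds with small data in critical Sobolev spaces: energy critical case}, J. Eur. Math. Soc. 25 (2023), 4879--4969.

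\bibitem{MZW08} L. Ma, L. Zhao and J. Wang, \emph{Uniqueness of Schr\"odinger flow via energy inequality}, arXiv:0810.2886.

\bibitem{M07} H. McGahagan, \emph{An approximation scheme for Schr\"odinger maps}, Comm. Partial Differential Equations 32 (2007), 375--400.

\bibitem{P63} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 11 (1963), 95--100.

\bibitem{S20} I. Shimizu, \emph{On uniqueness for Schr\"odinger maps with low regularity large data}, arXiv:2003.00679.

\bibitem{SW18} C. Song and Y. Wang, \emph{Uniqueness of Schr\"odinger flow on manifolds}, Comm. Anal. Geom. 26 (2018), 217--235.

\bibitem{SSB86} P.-L. Sulem, C. Sulem and C. Bardos, \emph{On the continuous limit for a system of classical spins}, Comm. Math. Phys. 107 (1986), 431--454.

\bibitem{T18} T. Tao, \emph{Finite time blowup for a supercritical defocusing nonlinear Schr\"odinger system}, Anal. PDE 11 (2018), 383--438.

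\bibitem{TZ26} L. Tu and Y. Zhou, \emph{Low-regularity Schr\"odinger map flow on high-dimensional periodic domains}, arXiv:2606.12926.

\bibitem{Y63} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. i Mat. Fiz. 3 (1963), 1032--1066.

\end{thebibliography}

\end{document}
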